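# Symplectic singularities up to finitely many seeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in each dimension every symplectic singularity is obtained from one of finitely many conical symplectic varieties by two explicit operations. The first involves a torus, the second a finite group of automorphisms of this torus. In dimension four this describes, with finitely many exceptions, all isolated symplectic singularities with trivial local fundamental group.

Symplectic singularities of dimension two form a series $A$ carrying a torus action, a series $D$ obtained from it by an involution, and three exceptions. In higher dimension, Beauville [Bea] asked for the isolated ones with trivial local fundamental group. Bonnafé's equations for dihedral Calogero–Moser spaces [Bon] led to the first examples $\mathcal Y(d)$ beyond minimal nilpotent orbits [BBFJLS]. They are charts in a blow-up of the quotient of $\mathbb C^4/\mu_d$ by an involution. Namikawa [Na4] then found toric hyperkähler examples. We show that these two constructions are typical:

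- For each $n$ there is a **finite** set of conical symplectic varieties, the *seeds*, with the following property. Every symplectic singularity of dimension $2n$, isolated or not, lies on a crepant partial resolution of a quotient $M/W$. Here $M$ is a symplectic cone with an action of $T\rtimes W$, the group $T$ is a torus, $W\subset\operatorname{Aut}(T)$ is finite, and the Hamiltonian reduction of $M$ by $T$ is a seed (Theorem 4.3).
- The variety $M$ is given by an explicit formula in terms of its seed and of discrete data.
- If the smooth locus is simply connected, then $W$ is a Weyl group and the singularity is an explicit affine blow-up of $M/W$ (Theorem 4.4).
- All but finitely many four-dimensional isolated symplectic singularities with trivial local fundamental group belong to three explicit families (Theorem 5.1).

The finiteness comes from Birkar's theorems [Bi1, Bi2], and we do not determine the seeds.

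It was known that symplectic singularities form a countable set [Na1, XZ]. The classification results known to us concern special classes: a smooth projective tangent cone [Bea], a Hamiltonian torus of half the dimension [Na5], an isolated singularity with a symplectic resolution [LL], or Coulomb branches of unitary quivers [BLSS]. When $M$ is toric hyperkähler, our blow-up is a version of the transverse Hilbert scheme of Bielawski and Foscolo [BF], and it is close to the codimension one description of Coulomb branches in [BFN]. Orders of forms along valuations are used as in [XZ]. Lemma 1.5 is a variant of the rigidity of symplectic degenerations due to Namikawa and Odaka (see [XZ]). The use of complements to produce tori is inspired by [BFMS].

***Notation.*** Varieties are complex, and we follow [Kol] for the minimal model program. A *symplectic variety* is a normal variety with canonical singularities and a symplectic form on its smooth locus. It is a *symplectic cone* if it is affine and positively graded, with a homogeneous form of positive degree. Cones that differ by rescaling the grading are identified. Xu and Zhuang proved Kaledin's conjecture: every symplectic singularity is analytically isomorphic to the vertex of a symplectic cone [XZ, Theorem 1.2]. It is therefore enough to study cones.

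> **Hypothesis.** *We fix a symplectic cone $X=\operatorname{Spec}R$ of dimension $2n$, with function field $K$ and form $\omega$ of degree $\ell$. We put $e=n\ell$. We write $\lambda$ for the contraction of $\omega/\ell$ with the Euler field, so that $d\lambda=\omega$. We fix a maximal torus $T_0$ of the group of graded symplectic automorphisms of $X$.*

## 1. Valuations and differential forms

### 1.A. Orders and residues

A *divisorial* valuation is a positive rational multiple $v$ of some $\operatorname{ord}_F$. For a rational form $\eta$, let $v(\eta)$ be the least value of $v$ on the coefficients of $\eta$ in a logarithmic basis along $F$. This number is unchanged by finite field extensions. We put $v(\eta)=0$ if $v$ is trivial.

We call $\eta$ *logarithmic* at $v$ if $v(\eta)\ge0$; then so is $d\eta$. A logarithmic 1-form has a residue, normalized by $\operatorname{Res}_v(g\,d\log h)=v(h)\bar g$. The form is *regular* at $v$ if this residue vanishes. Residues are compatible with extensions of valued fields.

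Put $A(v)=v(\omega^n)$. If $v$ is centred on $X$, this is its log discrepancy, so it is positive. If $A(v)=0$ and $\omega$ is logarithmic at $v$, then the Poisson bivector is logarithmic too, and
$$v(\{g,h\})\ge v(g)+v(h).\tag{1.1}$$

We use the extension theorem [GKKP, Theorems 1.4 and 1.5].

**(1.2)** *Let $(Y,E)$ be an lc pair with $E$ reduced. Let $\eta$ be a form that, in codimension one, has only logarithmic poles along $E$. Then $\eta$ is logarithmic at every divisorial valuation centred on $Y$. If $Y$ is klt and $E=0$, then $\eta$ is regular on every resolution.*

Let $L(z)=L(z_1,\dots,z_r)$ be a purely transcendental extension of a function field $L$. Let $T$ be the torus that scales the $z_i$, and $\Lambda$ its cocharacter lattice. For $w$ trivial or divisorial on $L$ and $\gamma\in\Lambda_{\mathbb Q}$, put
$$w_\gamma\Big(\sum g_\chi z^\chi\Big)=\min_\chi\big(w(g_\chi)+\langle\gamma,\chi\rangle\big).$$
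We write $0_\gamma$ when $w$ is trivial. All $T$-invariant divisorial valuations are of this form. A logarithmic basis for $w_\gamma$ is obtained by adding the $d\log z_i$ to one for $w$.

If $u$ is divisorial on $L(z)$, put $\hat u=w_\gamma$, where $w=u|_L$ and $\gamma=(u(z_i))_i$. Then $u\ge\hat u$ on $L[z^{\pm1}]$. For a non-zero top form $\Theta$ of $L$,
$$u(d\log z_1\wedge\dots\wedge d\log z_r\wedge\Theta)\ge w(\Theta),\quad\text{with equality if and only if }u=\hat u.\tag{1.3}$$
Indeed, the difference is the log discrepancy of $u$ for a normal crossing pair on the product of $(\mathbb P^1)^r$ with a model of $L$, and the lc places of this pair are monomial.

### 1.B. Cones

Let $C$ be a positively graded affine variety with canonical singularities, whose canonical sheaf is generated by a form $\Theta$ of degree $e'>0$. For a $\mathbb C^\times$-invariant valuation $v$, let $v^{(t)}$ be the invariant valuation with value $v(g)+t\deg g$ on homogeneous functions $g$. The same formula then holds for homogeneous forms.

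We recall the standard dictionary for Seifert bundles [Kol, §9.3].

- The variety $P=\operatorname{Proj}\mathbb C[C]$ carries a boundary $\Delta$ with coefficients of the form $1-1/j$, and $(P,\Delta)$ is klt log Fano. If $q\Delta$ is integral, then $H^0(P,-q(K_P+\Delta))=\mathbb C[C]_{qe'}$.
- The effective divisors $\mathbb Q$-linearly equivalent to $-(K_P+\Delta)$ are the $\frac{e'}k\operatorname{div}f$, with $f$ homogeneous of degree $k>0$.
- For a prime divisor $\nu$ over $P$, let $\nu^\circ$ be its invariant extension with $\nu^\circ(\Theta)=0$. The log discrepancy of $(P,\Delta+\frac{e'}k\operatorname{div}f)$ at $\nu$ is $a_f(\nu)=-\frac{e'}k\nu^\circ(f)$. That of $(P,\Delta)$ is $a(\nu)=\max_fa_f(\nu)$.

By (1.3), the pair $(P,\Delta+\frac{e'}k\operatorname{div}f)$ is lc if and only if
$$u(\Theta)\ge\tfrac{e'}k\,u(f)\quad\text{for all divisorial valuations $u$ of }\mathbb C(C).\tag{1.4}$$
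We then call $f$ a *complement* on $C$.

We shall also use that the lc places of a pair are invariant under any connected group acting on the pair.

### 1.C. Degenerations

**Lemma 1.5.** *Let $w$ be a prime divisor over $X$, invariant under $\mathbb C^\times\times T_0$, that is the only lc place of an lc pair $(X,c\operatorname{div}h_0)$ with $h_0\in R$. Put $v=w^{(-A(w)/e)}$. If $v$ is non-trivial and $\omega$ is logarithmic at $v$, then $v(g)=0$ for all non-zero homogeneous $g\in R^{T_0}$.*

*Proof.* The algebra $\bigoplus_{j\in\mathbb Z}\{g\in R\mid w(g)\ge j\}\,t^{-j}$ is normal, and finitely generated by [BCHM]. Let $\mathcal X$ be its spectrum. The Cartier divisor $\mathcal X_0=\{t=0\}=\operatorname{Spec}\operatorname{gr}_wR$ is integral. The form $t^{-A(w)}\omega^n\wedge d\log t$ generates $K_{\mathcal X}+\mathcal X_0$.

Let $u_s$ be a valuation centred on $\mathcal X$ and invariant under scaling of $t$, with $s=u_s(t)$. Then $s\ge0$, and $u\ge sw$ on $R$. Its log discrepancy for $(\mathcal X,\mathcal X_0)$ is $A(u)-sA(w)$, and
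$$A(u)\ge c\,u(h_0)\ge cs\,w(h_0)=sA(w).$$
Equality forces $u=sw$. So $(\mathcal X,\mathcal X_0)$ is plt, and $\mathcal X_0$ is normal.

Since $A(v)=0$, we have $v(\omega)=0$, so $A(w)/n=w(\omega)$ is an integer. By (1.1), $t^{A(w)/n}\{\,,\}$ is a Poisson bracket on $\mathcal X$. Its top power is dual to the relative volume form $t^{-A(w)}\omega^n$. Hence the smooth locus of $\mathcal X_0$ is symplectic.

On $\operatorname{gr}_wR=\operatorname{gr}_vR$, the derivation given by the $v$-degree is a Poisson derivation commuting with the Euler field. Its contraction with the Liouville form is therefore, up to sign, a Hamiltonian $\bar h$ for it. By normality $\bar h$ is regular. It is $T_0$-invariant, of degree $\ell$ and of $v$-degree $0$.

Lift $\bar h$ to $h\in R_\ell^{T_0}$. Then $\{h,-\}$ preserves the $v$-filtration of each $R_k$ and acts by the scalar $j$ on $\operatorname{gr}^j_v$. So it is diagonalizable with rational eigenvalues. It commutes with $T_0$, hence lies in $\operatorname{Lie}T_0$ by maximality. It therefore kills $g$, which gives $v(g)=0$. ∎

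## 2. Torus fibrations

### 2.A. Definition

Let $\tilde K=L(z_1,\dots,z_r)$ be a finite Galois extension of $K$ with group $W$. Let $\tilde X=\operatorname{Spec}\tilde R$ be the normalization of $X$ in $\tilde K$. We keep the notation $T$, $\Lambda$ of §1.A.

**Definition 2.1.** These data form a *torus fibration of rank $r$* of $X$ if the following conditions hold.

- **(T1)** The group $W$ stabilizes $L$ and $L[z^{\pm1}]$, so it normalizes $T$, and it acts faithfully on $T$. The grading extends $W$-equivariantly to $\tilde R$, the field $L$ is $\mathbb C^\times$-stable, and the $z_i$ are homogeneous. The form $\lambda$ is $T$-invariant.
- **(T2)** The ring $\tilde R\cap L$ is finitely generated with fraction field $L$, and $L\tilde R=L[z^{\pm1}]$. We put $\mathcal B=\operatorname{Spec}(\tilde R\cap L)$.
- **(T3)** For every divisorial $w$ centred on $\mathcal B$, there is $\gamma\in\Lambda_{\mathbb Q}$ such that $A(w_\gamma)>0$ and $\lambda$ is regular at $w_\gamma$.

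The fibration is *adapted* if $R\cap L\subset R^{T_0}$.

By (T1), we can write
$$\lambda=\sum\phi_i\,d\log z_i+\beta,\qquad\phi_i\in L,\quad\beta\in\Omega^1_L,$$
with $\phi_i$ and $\beta$ of degree $\ell$. Up to a constant, $\omega^n=d\log z_1\wedge\dots\wedge d\log z_r\wedge\Theta$, where
$$\Theta=d\phi_1\wedge\dots\wedge d\phi_r\wedge(d\beta)^{n-r}.$$
In particular $r\le n$, the $\phi_i$ are algebraically independent, and $W$ acts faithfully on $L$.

Condition (T3) says two things. First, the $\phi_i$ define a morphism $\phi:\mathcal B\to\mathfrak t^*$. Second, for $w$ centred on $\mathcal B$, we have $w(\Theta)>0$ and $\beta$ is logarithmic at $w$, with residue $-\langle\gamma,\bar\phi\rangle$ for some $\gamma\in\Lambda_{\mathbb Q}$.

It follows that $\Theta/\phi_1\cdots\phi_r$ is logarithmic at such a $w$. Thus, for any choice of linear coordinates $\phi_i$ on $\mathfrak t^*$,
$$w(\Theta)\ge\sum_iw(\phi_i).\tag{2.2}$$

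**Lemma 2.3.** *A faithful graded symplectic action of a torus $T$ on $X$ defines a torus fibration with $W=1$ and $\mathcal B=X/\!/T$. Every divisorial $w$ centred on $\mathcal B$ has an extension $w_\gamma$ centred on $X$.*

*Proof.* If $\gamma\ne0$, then $A(0_\gamma)=0$, so $0_\gamma$ is not centred on $X$. The weights of $T$ in $R$ therefore fill the whole character lattice. This gives (T1) and (T2).

Let $g_jz^{\chi_j}$ be generators of $R$. If $\sum n_j\chi_j=0$ with $n_j\in\mathbb N$, then $\prod g_j^{n_j}\in R^T$, so $\sum n_jw(g_j)\ge0$. By Farkas' lemma, some $w_\gamma$ is non-negative on $R$. Now (T3) follows from (1.2). ∎

### 2.B. Construction

The next result produces tori from valuations.

**Proposition 2.4.** *Let $V$ be a finite set of divisorial valuations of $K$, and put $B=\{g\in R\mid v(g)\ge0\text{ for all }v\in V\}$. Assume that:*

1. *for $v\in V$, we have $A(v)=0$ and $\lambda$ is logarithmic at $v$;*
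2. *$B\subset R^{T_0}$, and $B$ contains a complement $f$ on $X$.*

*Then every $v\in V$ is trivial on $B$, and $X$ has an adapted torus fibration with $R\cap L=B$.*

*Proof.* **Step 1: a proper model.** Let $k=\deg f$. Let $\bar X=\operatorname{Proj}R[x]$ with $\deg x=1$, and let $H$ be the divisor at infinity. By §1.B, $\bar X$ is of Fano type. The Calabi–Yau pair $(\bar X,H+\frac ek\overline{\operatorname{div}f})$ has log discrepancies $A(u)-\frac eku(f)$, so it is lc. The elements of $V$ are exceptional lc places of this pair. They are thus $\mathbb C^\times$-invariant, and $B$ is graded.

By [BCHM] there is a $\mathbb Q$-factorial variety $\bar Y\to\bar X$ of Fano type that extracts exactly $V$. Then $B=\Gamma(\bar Y\setminus H,\mathcal O)$. Run a minimal model program for $H$, so that $H$ becomes semiample, and remove $H$. This shows that $B$ is finitely generated, and gives a proper morphism
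$$\pi:Y\to\operatorname{Spec}B,\qquad\pi_*\mathcal O_Y=\mathcal O,$$
with rationally connected general fibre.

On $Y$ we have $\operatorname{div}\omega^n=-E$, where $E$ is reduced and its components come from $V$. All other prime divisors of $Y$ are divisors of $X$. Since $f$ is regular on $Y$, the pair $(Y,E)$ is lc by (1.4). So by (1.2) and properness:

$(*)$ *If $u$ is divisorial and $u\ge0$ on $B$, then $A(u)\ge0$ and $\lambda$ is logarithmic at $u$.*

We replace $(Y,E)$ by a $\mathbb Q$-factorial dlt modification.

**Step 2: if $u_0\ge0$ on $B$ and $A(u_0)=0$, then $u_0$ is trivial on $B$.** By (1.4), $u_0(f)=0$. So $u_0$ is an lc place of the above pair, and is $\mathbb C^\times$-invariant. Suppose that $u_0(g)>0$ for some homogeneous $g\in B$.

Passing to powers, we may assume that $f,g\in B_k$, that $k>e$, and that $B_k$ generates $\bigoplus_jB_{jk}$. Apply Bertini's theorem on a resolution of the linear system $B_k$ on $\operatorname{Proj}R$. Since $e/k<1$, a general element of $B_k$ is a complement, and its lc places $\nu$ satisfy $a_h(\nu)\le0$ for all $h\in B_k$. Replace $f$ by such an element. We then have:

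$(**)$ *If $v$ is invariant and divisorial, and $A(v)=v(f)=0$, then $v\ge0$ on $B$.*

For $t\gg0$, the valuation $u_0^{(t)}$ is centred on $X$. It is an lc place of $(X,\frac ek\operatorname{div}f)$, and it takes a larger value on $g$ than on $f$. So the minimum $\theta$ of $u(f)/u(g)$ over the lc places $u$ of this pair satisfies $0<\theta<1$. For small $\varepsilon>0$, the pair
$$\big(X,\ \tfrac ek(1-\varepsilon)\operatorname{div}f+\tfrac ek\,\varepsilon\theta\operatorname{div}g\big)$$
is lc, and its lc places are those attaining this minimum.

By tie breaking on the affine klt variety $X$, one of them, say $w$, is the only lc place of some pair $(X,c\operatorname{div}h_0)$. It is invariant under $\mathbb C^\times\times T_0$, being an lc place of $(X,\frac ek\operatorname{div}f)$. The valuation $v=w^{(-A(w)/e)}$ satisfies $A(v)=v(f)=0$ and $v(g)>0$. By $(**)$ and $(*)$, the form $\omega$ is logarithmic at $v$. This contradicts Lemma 1.5.

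**Step 3: the general fibre of $X\to\operatorname{Spec}B$ is a torus.** Let $b$ be a general point and $r=\dim Y_b$. The restriction of $\lambda$ to a log resolution of $Y_b$ is a global logarithmic form, hence is closed by Deligne's theorem. So $Y_b$ is isotropic.

By (1.1), $B$ is a Poisson subalgebra of $R$. By isotropy, each tangent vector to the fibre is the Hamiltonian vector of a covector at $b$. Such a Hamiltonian vector is tangent to the fibre exactly when the covector is conormal to the symplectic leaf through $b$. Local Casimir functions near $b$ therefore give $r$ commuting vector fields. They trivialize the tangent bundles of the smooth loci of $X_b$ and $Y_b\setminus E_b$, and by (1.1) they are tangent to $E_b$.

As $Y_b$ is projective and rationally connected, these fields generate a connected commutative linear algebraic group $G\subset\operatorname{Aut}(Y_b,E_b)$. It has a dense orbit, which we identify with $G$. The exterior product of the fields is a non-zero section of the trivial sheaf $\mathcal O(-K_{Y_b}-E_b)$. So the invariant volume form of $G$ has divisor $-E_b$. Since $(Y_b,E_b)$ is lc, $G$ has no additive factor: it is a torus.

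For a character $\chi$ of $G$, the form $d\log\chi$ is constant on our frame. It is therefore regular on the smooth locus of $X_b$, and $\chi$ is a unit on $X_b$. Conversely, every prime divisor of $G\subset Y_b\setminus E_b$ is a divisor of $X_b$. Hence $X_b=G$.

**Step 4: conclusion.** The geometric generic fibre is then a torus too. Let $L$ be the Galois extension of $\operatorname{Frac}B$ that splits its lattice of units modulo constants, and let $W$ be its group, which acts faithfully on this lattice. By Hilbert's Theorem 90, $R\otimes_BL=L[z^{\pm1}]$. Put $\tilde K=L(z)$. By Step 2, $R\cap L=B$. So $\tilde R\cap L$ is the integral closure of $B$ in $L$, and (T2) holds.

The coefficients of $\lambda$ in a basis formed by the $d\log z_i$ and a basis of $\Omega^1_L$ are Laurent polynomials. By $(*)$, every $0_\gamma$ is non-negative on them. So they lie in $L$, and $\lambda$ is $T$-invariant.

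Let $w$ be centred on $\mathcal B$ and put $u=w_0|_K$. By $(*)$ and Step 2, $A(u)>0$ and $\lambda$ is logarithmic at $u$. In particular the $\phi_i$ are regular on $\mathcal B$. For (T3) it remains to show that $\operatorname{Res}_u\lambda$ is a rational combination of the $\bar\phi_i$.

The components $E_j$ of $E$ are normal, and by (1.2) the residue $\rho_j$ of $\lambda$ along $E_j$ is a regular function on $E_j$. Near the centre of $u$ on $Y$, choose lifts $\tilde\rho_j$ and equations $g_j$ of some multiple $qE_j$. The form $\lambda-\frac1q\sum\tilde\rho_j\,d\log g_j$ is regular in codimension one on the klt variety $Y$, hence is regular at $u$. So $\operatorname{Res}_u\lambda$ is a rational combination of the values of the $\rho_j$ at the centre of $u$.

By Step 2 and (1.3), each $E_j$ is the restriction of some $0_\gamma$. So $\rho_j$ is a root of
$$\prod_{\sigma\in W}\big(t-\langle\sigma\gamma,\phi\rangle\big)\in B[t].$$
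Its value at the centre of $u$ is therefore one of the $\langle\sigma\gamma,\bar\phi\rangle$. This proves (T3).

Finally, $L$ is generated over $\operatorname{Frac}B$ by the $\phi_i$. The construction is canonical and $\lambda$ has degree $\ell$, so a $W$-invariant polynomial of degree $j$ in $\phi$ is an element of $B_{j\ell}$. The grading thus extends to $R[\phi]$, with $\deg\phi_i=\ell$, and then to its normalization $\tilde R$. The group $\mathbb C^\times$ stabilizes each line $Lz_i$, so the $z_i$ can be chosen homogeneous. This gives (T1). ∎

## 3. Geometry of a torus fibration

In this section we fix a torus fibration of $X$. A *root* of a reflection $s\in W$ is a primitive vector $\alpha\in\Lambda$ with $s\alpha=-\alpha$.

### 3.A. Divisors

**Lemma 3.1.** *Let $u$ be a valuation of $\tilde K$ with value group $\mathbb Z$, lying over a prime divisor $F$ of a model of $K$ with $A(F)=1$. Assume that $w=u|_L$ is non-trivial and centred on $\mathcal B$. Then $w(\Theta)=1$, and one of the following holds:*

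1. *$u$ is unramified over $K$, and $u=\hat u$;*
2. *$u\neq\hat u$, the inertia group of $u$ is generated by a reflection, and $w(\langle\alpha,\phi\rangle)=1$ for its root $\alpha$.*

*Proof.* Let $\sigma$ generate the inertia group, and let $k$ be its order. Then $A(u)=k$. By (1.3), the positive integer $w(\Theta)$ is at most $k$, with equality if and only if $u=\hat u$. This settles the case $k=1$.

Let $k>1$. Choose $\chi$ not fixed by $\sigma$ and $g\in L$ such that $u(gz^\chi)=0$; this is possible after replacing $\chi$ by a multiple. The function $\sigma(gz^\chi)-gz^\chi$ has positive value for $u$ and value zero for $\hat u$. So $u\ne\hat u$ and $w(\Theta)<k$.

Let $\zeta$ be the eigenvalue of $\sigma$ on a uniformizer. Choose coordinates with $\sigma\phi_i=\zeta^{j_i}\phi_i$ and $0\le j_i<k$. Then $w(\phi_i)\ge j_i$. Since $\sigma$ is a real matrix, $\sum j_i=kc/2$, where $c$ is the number of its eigenvalues different from $1$. By (2.2), $kc/2\le w(\Theta)<k$. Hence $c=1$ and $k=2$, and the result follows. ∎

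Let $\mathcal U$ be the set of prime divisors of $\tilde X$ that are non-trivial on $L$. The other prime divisors are unramified, since $W$ acts faithfully on $L$. By (T2),
$$\tilde R=\{g\in L[z^{\pm1}]\mid u(g)\ge0\text{ for all }u\in\mathcal U\}.$$
Intersecting with $L$, we see that every prime divisor of $\mathcal B$ lies under some $u\in\mathcal U$. By Lemma 3.1 and (T3), the form $\Theta$ generates $K_{\mathcal B}$, and $\mathcal B$ has canonical singularities.

### 3.B. The seed

On any smooth variety with a birational morphism to $\mathcal B$, condition (T3) allows us to write locally
$$\beta=\beta'-\sum_j\langle\gamma_j,\phi\rangle\,d\log x_j,\qquad\Theta=d\phi_1\wedge\dots\wedge d\phi_r\wedge(d\beta')^{n-r}.\tag{3.2}$$
Here $\beta'$ is regular, and the $x_j$ are equations of the poles of $\beta$.

**Proposition 3.3.** *The morphism $\phi$ is flat, and $S=\phi^{-1}(0)$ is a symplectic cone of dimension $2n-2r$. For non-zero $a\in\Lambda$, the divisor $\mathcal B_a$ of $\langle a,\phi\rangle$ is prime, and $(\mathcal B,\mathcal B_a)$ is plt.*

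*Proof.* We may assume that $r\ge1$. By (2.2), the pair $(\mathcal B,\sum\operatorname{div}\phi_i)$ is lc. By repeated adjunction, $S$ is slc of pure codimension $r$, and its components are lc centres. As $\mathcal B$ is a Cohen–Macaulay cone, $\phi$ is flat.

Let $C\subset S$ be any lc centre. By tie breaking at the generic point of $C$, there is an lc place with centre $C$ that is extracted by a plt blow-up there. Realize it as a smooth divisor $F$ on a resolution of $\mathcal B$. The general fibre of $F\to C$ is then rationally connected.

Since $\phi$ vanishes on $F$, the forms $\beta'|_F$ of (3.2) glue to a regular 1-form on $F$. By rational connectedness, this form is generically pulled back from $C$. On the other hand $\Theta/\phi_1\cdots\phi_r$ has a non-zero residue along $F$, so $(d\beta'|_F)^{n-r}\ne0$. Therefore $\dim C\ge2n-2r$, and $C$ is a component of $S$.

All components of $S$ contain the vertex, and an intersection of lc centres is a union of lc centres. So $S$ is irreducible and is a minimal lc centre. By adjunction, $S$ is normal and klt. It is also Gorenstein, hence canonical.

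Along the smooth locus of $S$, both $\mathcal B$ and $\phi$ are smooth. By (3.2), the forms $d\beta'|_S$ glue to a symplectic form of degree $\ell$.

Finally, $S$ is a complete intersection in the cone $\mathcal B_a$. By Elkik's theorem, $\mathcal B_a$ is normal with rational Gorenstein singularities. The last assertion follows by inversion of adjunction. ∎

We record a consequence of the plt property.

**(3.4)** *If $w$ is integer-valued and centred on $\mathcal B$, if $w(\Theta)=1$ and if $w(\langle a,\phi\rangle)>0$, then $w=\operatorname{ord}_{\mathcal B_a}$.*

### 3.C. The variety $M$

Let $\mathbb C[M]$ be the subalgebra of $\tilde R$ spanned by its $T$-eigenvectors:
$$\mathbb C[M]=\bigoplus_\chi\tilde R\cap Lz^\chi=\{g\in L[z^{\pm1}]\mid\hat u(g)\ge0\text{ for all }u\in\mathcal U\}.$$

**Proposition 3.5.** *The spectrum $M$ of this algebra is a symplectic cone. It has a faithful action of $T\rtimes W$, with moment map $\phi$ and $M/\!/T=\mathcal B$. There are pairwise non-proportional non-zero vectors $a_1,\dots,a_m\in\Lambda$ and a homomorphism $\chi\mapsto D_\chi$ from the characters of $T$ to the Weil divisors of $\mathcal B$, such that*
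$$\mathbb C[M]=\bigoplus_\chi H^0(\mathcal B,\mathcal O(D_\chi))\ \prod_{i=1}^m\langle a_i,\phi\rangle^{\max(0,-\langle a_i,\chi\rangle)}\ z^\chi.\tag{3.6}$$

*Proof.* Let $u\in\mathcal U$ and write $\hat u=w_\gamma$, with $\gamma\in\Lambda$. By Lemma 3.1, $A(\hat u)=1$. The form $\lambda$ has the same residue $\operatorname{Res}_w\beta+\langle\gamma,\bar\phi\rangle$ at $u$ and at $\hat u$, so it is regular at $\hat u$.

Suppose that $\lambda$ is also regular at $w_{\gamma'}$, with $\gamma'\ne\gamma$. Then $\langle\gamma-\gamma',\phi\rangle$ vanishes at $w$. By (3.4), $w=\operatorname{ord}_{\mathcal B_a}$, where $a$ is proportional to $\gamma-\gamma'$.

So, over a prime divisor $D$ of $\mathcal B$, the vectors $\gamma$ that occur reduce to a single one $\gamma_D$, except for finitely many divisors $D=\mathcal B_{a_i}$. Over those, their convex hull is a segment $[\gamma_D,\gamma_D+a_i]$. Almost all $\gamma_D$ vanish. Put $D_\chi=\sum\langle\gamma_D,\chi\rangle D$.

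The right-hand side of (3.6) is the algebra $\mathbb C[M']$ defined by those $\hat u$ that lie over divisors of $\mathcal B$. It is normal. On each cone cut out by the hyperplanes $a_i^\perp$, it is a multi-section ring on the affine klt variety $\mathcal B$. So it is finitely generated [BCHM].

A prime divisor of $M'$ is either one of these $\hat u$ or a divisor of $L[z^{\pm1}]$. In both cases $\omega$ is regular and non-degenerate along it. An invariant divisorial valuation centred on $M'$ is non-trivial on $L$, since all weights occur in $\mathbb C[M']$. By (T3), it has positive log discrepancy. Using an equivariant resolution, we conclude that $M'$ is a symplectic variety.

It remains to treat the $\hat u=w_\gamma$ for which $w$ is exceptional over $\mathcal B$. The Farkas argument of Lemma 2.3 gives some $w_{\gamma'}$ centred on $M'$, and $\lambda$ is regular there by (1.2). By the second paragraph, $\gamma'=\gamma$. So $\hat u\ge0$ on $\mathbb C[M']$, and $M=M'$. The remaining assertions follow from the inclusion $\mathbb C[M]\subset\tilde R$. ∎

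In particular $\phi:\mathcal B\to\mathfrak t^*$ is a graded Poisson deformation of the Hamiltonian reduction $S=M/\!/\!/T$. Its relative symplectic form is $d\beta$.

### 3.D. Periods

We recall Namikawa's theory ([Na3], see also [Los, §2]). Let $S'\to S$ be a $\mathbb Q$-factorial terminalization and put $\mathfrak h_S=H^2(S'_{\rm reg},\mathbb C)$. Then $S'$ has a universal graded Poisson deformation $\mathcal S'\to\mathfrak h_S$, whose period map is the identity. This deformation is locally trivial. Together with the $\mathbb C^\times$-action, this makes the family of smooth loci topologically trivial. Its affinization is pulled back from the universal graded Poisson deformation of $S$, whose base is the quotient of $\mathfrak h_S$ by a finite group.

We normalize periods as follows: if $\eta$ has constant residues $-c_D$ along divisors $D$, then $[d\eta]=\sum c_D\,c_1(D)$.

**Proposition 3.7.** *The deformation $\mathcal B$ is induced by a linear map $p:\mathfrak t^*\to\mathfrak h_S$ defined over $\mathbb Q$. On the smooth locus of the fibre over a character $\chi$, the class of the symplectic form is $c_1(D_\chi)$.*

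*Proof.* The classifying map lifts to a map $p$ to $\mathfrak h_S$ on a finite cover of $\mathfrak t^*$. Pull back $\mathcal S'$ by $p$. By (T3), the residue of $\beta$ along each prime divisor $D$ of this family is a rational linear form $-c_D(\phi)$. So, on a small open subset of $\mathfrak t^*$, the period is
$$p(\phi)=\sum c_D(\phi)\,c_1(D).$$
The classes $c_1(D)$ are constant and integral. So $p$ is a rational linear map there. The classifying map is algebraic, hence is induced by this linear map everywhere.

The second assertion follows from (3.2), since $\operatorname{Res}_D\beta=-\langle\gamma_D,\phi\rangle$ on $\mathcal B$. ∎

## 4. Finiteness

### 4.A. Fibrations of maximal rank

We use two theorems of Birkar. By [Bi1, Theorem 1.7], there is an integer $N$, depending only on $n$, with the following property. Every klt log Fano pair $(P,\Delta)$ of dimension less than $2n$, with coefficients of the form $1-1/j$, admits $\Delta^+\ge\Delta$ such that $(P,\Delta^+)$ is lc and $N(K_P+\Delta^+)\sim0$. By [Bi2, Theorem 1.1], those pairs that are moreover $1/N$-lc form a bounded family.

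By Lemma 2.3 applied to $T_0$, the cone $X$ has an adapted torus fibration. **We choose one of maximal rank.** Let $(P,\Delta)$ be the log Fano pair attached to $(\mathcal B,\Theta)$ as in §1.B. Note that $\deg\Theta=e$.

**Proposition 4.1.** *The pair $(P,\Delta)$ is $1/N$-lc.*

*Proof.* Suppose that $a(\nu)<1/N$ for some prime divisor $\nu$ over $P$. Put $v=\nu^\circ$.

We first show that $\beta$ and the $\phi_i$ are logarithmic at $v$. Since $a(\nu)\ge a_f(\nu)$ for all $f$, the valuation $v^{(a(\nu)/e)}$ is centred on $\mathcal B$. By (T3), $v(\beta)$ and the $v(\phi_i)$ are at least $-a(\nu)/n$, hence larger than $-1/n$.

The subgroup of $\mathbb C^\times$ acting trivially on $L$ fixes $\beta$ and the $\phi_i$, which are not all zero. So $L$ contains an element $t$ of degree $\ell$. A form of degree $j\ell$ can be written $t^j(\eta_0+\eta_1\wedge d\log t)$, with $\eta_0$ and $\eta_1$ defined on $P$. Its order at $v$ therefore lies in $j\,v(t)+\mathbb Z$. Applied to $\Theta$, this gives $v(t)\in\frac1n\mathbb Z$. So the orders of $\beta$ and the $\phi_i$ lie in $\frac1n\mathbb Z$, and they must be non-negative.

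Next, apply Birkar's first theorem to the quotient of $(P,\Delta)$ by $W$, and pull back. We obtain a $W$-invariant complement $f$ on $\mathcal B$ for which $a_f$ takes values in $\frac1N\mathbb Z$. Since $0\le a_f(\nu)\le a(\nu)<1/N$, we get $v(f)=0$. Moreover $f\in R\cap L$, and by (1.3), $f$ is a complement on $X$.

Let $V$ consist of the restrictions to $K$ of $v_0$ and of the $0_{\pm\gamma}$, where $\gamma$ runs over a basis of $\Lambda$. At each of them $A$ vanishes, $\lambda$ is logarithmic and $f$ is a unit. The associated algebra is
$$B=\{g\in R\cap L\mid v(g)\ge0\}\subset R^{T_0}.$$
Proposition 2.4 gives an adapted torus fibration over $\operatorname{Spec}B$, and shows that $v$ is trivial on $B$. As $v$ is non-trivial on $L$, we have $\dim B<\dim\mathcal B$. The new fibration has larger rank, a contradiction. ∎

**Proposition 4.2.** *The cone $S$ belongs to a finite set that depends only on $n$.*

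*Proof.* We may assume that $S$ is not a point. By Proposition 4.1, the pair $(P,\Delta)$ lies in a bounded family and its coefficients lie in a finite set. So there is $q$, depending only on $n$, such that $-q(K_P+\Delta)$ is Cartier and base point free.

Hence $\mathbb C[\mathcal B]$ has a homogeneous system of parameters of degree $qe$. It is Gorenstein, with canonical module generated in positive degree. So it is a free module over these parameters, with generators of degree less than $2nqe$.

It follows that $S/\mu_\ell$ is a symplectic cone whose form has degree $1$ and whose ring is generated in degree at most $2qn^2$. There are only finitely many symplectic cones of given dimension generated in bounded degree [Na1]. The map $S\to S/\mu_\ell$ is étale in codimension one, because $\mu_\ell$ acts symplectically. Finally, the smooth locus of a symplectic cone has finite algebraic fundamental group [Na2], so it has finitely many such covers. ∎

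### 4.B. The structure theorem

We can now prove our main result.

**Theorem 4.3.** *For every $n$ there is a finite set $\mathcal E_n$ of symplectic cones with the following property. Let $X$ be a symplectic cone of dimension $2n$. Then there are a torus $T$, a finite subgroup $W\subset\operatorname{Aut}(T)$, and a symplectic cone $M$ of dimension $2n$ with a faithful graded symplectic action of $T\rtimes W$, such that:*

(a) *the reduction $S=M/\!/\!/T$ belongs to $\mathcal E_n$;*

(b) *$M/\!/T$ is the Poisson deformation of $S$ induced by a rational linear map $p:\mathfrak t^*\to\mathfrak h_S$, and $\mathbb C[M]$ is given by (3.6);*

(c) *$X$ is an open subset of a projective crepant partial resolution of $M/W$.*

*If $T$ is trivial, then $X\in\mathcal E_n$.*

*Proof.* Only (c) remains to be proved. Put
$$\delta=\prod_s\langle\alpha_s,\phi\rangle^2,$$
where $s$ runs over the reflections of $W$ and $\alpha_s$ is a root of $s$. By Lemma 3.1, every $u\in\mathcal U$ with $u(\delta)=0$ equals $\hat u$. So $\tilde R[\delta^{-1}]=\mathbb C[M][\delta^{-1}]$. The inclusion $\mathbb C[M]^W\subset R$ thus defines a birational morphism $X\to M/W$ that preserves the symplectic forms and is an isomorphism where $\delta\ne0$.

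Let $Y\to M/W$ be a $\mathbb Q$-factorial terminalization. Every prime divisor of $X$ has log discrepancy $1$ over $M/W$, so it appears on $Y$. Let $D$ be the sum of those components of $\{\delta=0\}\subset Y$ that are not divisors of $X$. Then $R=\Gamma(Y\setminus D,\mathcal O)$.

By [BCHM], the algebra $\bigoplus_{j\ge0}H^0(Y,\mathcal O(jD))$ is finitely generated, and its Proj is a birational contraction of $Y$ over $M/W$. This is a crepant partial resolution of $M/W$. The chart on which the canonical section of $\mathcal O(D)$ does not vanish is $\operatorname{Spec}R$. ∎

Conversely, every point of a crepant partial resolution of such a quotient $M/W$ is a symplectic singularity. By [XZ], Theorem 4.3 therefore describes exactly the symplectic singularities of dimension $2n$.

### 4.C. The simply connected case

Let $s\in W$ be a reflection with root $\alpha$. We call $\mathcal B_\alpha$ its *mirror*. If no $a_i$ is proportional to $\alpha$, then $M$ is a $T$-torsor over the generic point of the mirror. The part of the fixed locus $M^s$ over this point is empty or is a torsor under $T^s$. So $M^s$ has at most two components dominating the mirror, and they have codimension two.

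Assume that $W$ is generated by reflections and that no $a_i$ is proportional to a root. Let $\Sigma$ be a $W$-stable set of such components, containing at least one for each reflection. Define
$$X(M,W,\Sigma)=\operatorname{Spec}\big\{g\in\mathbb C[M][\delta^{-1}]^W\ \big|\ \operatorname{mult}_Z\,g\ge0\text{ for all }Z\in\Sigma\big\}.$$
The valuations $\operatorname{mult}_Z$ give crepant divisors over $M/W$. By the end of the previous proof, $X(M,W,\Sigma)$ is an open subset of a crepant partial resolution of $M/W$. For $W=1$ it is $M$.

**Theorem 4.4.** *In Theorem 4.3, assume that the smooth locus of $X$ is simply connected. Then $W$ is generated by reflections, each reflection acts trivially on its mirror, no $a_i$ is proportional to a root, and $X=X(M,W,\Sigma)$ for some $\Sigma$.*

*Proof.* By purity of the branch locus, $W$ is generated by the inertia groups of the divisors of $\tilde X$. By Lemma 3.1, these are generated by reflections, and the reflections that occur form a union of conjugacy classes. In a finite reflection group every class of reflections is needed to generate the abelianization. So every reflection occurs.

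Let $u$ be a divisor with inertia group $\langle s\rangle$. By (3.4), it lies over the mirror $\mathcal B_\alpha$, on which $s$ therefore acts trivially. The invariant valuations over $\mathcal B_\alpha$ at which $\lambda$ is regular form an affine line directed by $\alpha$. The element $s$ acts on this line as the reflection with fixed point $\hat u$.

Suppose that $\tilde X$ has an unramified divisor $u'$ over $\mathcal B_\alpha$. Then $u'=\hat u'$, and $\hat u$ is the midpoint of $u'$ and $su'$. Hence
$$u\ge\hat u\ge\min(u',su')\quad\text{on }L[z^{\pm1}].$$
So $u$ is redundant in the description of $\tilde R$. This is impossible for a prime divisor of a normal affine variety.

All divisors over $\mathcal B_\alpha$ therefore have inertia group $\langle s\rangle$ and the same $\hat u$. In particular no $a_i$ is proportional to $\alpha$. Each such $u$ has log discrepancy $2$. Its centre on $M$ meets the smooth locus and lies in $M^s$, which has codimension two there. So $u=\operatorname{mult}_Z$ for a component $Z$ of $M^s$. Let $\Sigma$ be the set of these components. ∎

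**Remark 4.5.** Take $M=\mathbb C^4/\mu_d$, where $\mu_d$ is the rotation subgroup of the dihedral group of order $2d$. Let $W$ be of order $2$ and let $\Sigma$ contain all components. In the notation of [Bon], $\delta$ is a multiple of $\mathbf{eu}_0^2-4qQ$. The variety $X(M,W,\Sigma)$ is then the chart $\mathcal Y(d)$ of [BBFJLS], whose vertex is the cuspidal singularity of the dihedral Calogero–Moser space. ■

## 5. Dimension four

Let $n=2$. If $r=2$, then $S$ is a point and $\mathcal B=\mathfrak t^*$. Formula (3.6) is then the coordinate ring of the toric hyperkähler variety attached to $a_1,\dots,a_m\in\mathbb Z^2$.

If $r=1$, then $m\le1$ and $S$ is a Kleinian singularity or a plane. Let $\Pi$ be the weight lattice of its root system. We may view $p$ as a dominant element of $\Pi_{\mathbb Q}$. Let $J$ be the set of simple roots orthogonal to $p$. The Brieskorn–Slodowy simultaneous resolution shows that the non-zero fibres of $\mathcal B\to\mathbb C$ have singularities of type $J$, and that $\operatorname{Cl}(\mathcal B)=\Pi/\mathbb ZJ$. By Proposition 3.7, the class of $D=D_1$ lifts the image of $p$ in $\Pi_{\mathbb Q}/\mathbb QJ$. We consider the following condition.

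$(\dagger)$ *Each connected component of $J$ is of type $A$, and $D$ generates the quotient of its weight lattice by its root lattice.*

**Theorem 5.1.** *With finitely many exceptions, every four-dimensional isolated symplectic singularity with trivial local fundamental group is the vertex of a variety $X(M,W,\Sigma)$ of one of the following types.*

**(I)** *$M$ is the toric hyperkähler variety attached to pairwise non-proportional primitive vectors $a_1,\dots,a_m\in\mathbb Z^2$. The group $W$ is trivial or a Weyl group of type $A_1$, $A_1\times A_1$, $A_2$, $B_2$ or $G_2$. It permutes the $\pm a_i$, and no $a_i$ is proportional to a root.*

**(II)** *$r=1$, $W=1$ and $(\dagger)$ holds. Either $m=0$, or $m=1$ and $a_1=\pm1$.*

**(III)** *$r=1$, $m=0$ and $(\dagger)$ holds. The group $W=\{\pm1\}$ acts trivially on $S$, so that $-p$ is conjugate to $p$ under the Weyl group of $S$.*

*Conversely, for any symplectic cone $M$ with an action of $T\rtimes W$ of one of these types, and any $\Sigma$, the symplectic variety $X(M,W,\Sigma)$ has at most isolated singularities.*

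*Proof.* By [XZ], the singularity is the vertex of a cone $X$. This cone is smooth elsewhere, and its smooth locus is simply connected. The cones with $r=0$ lie in the finite set $\mathcal E_2$.

For the others, Theorems 4.3 and 4.4 give all the assertions except $(\dagger)$ and the primitivity of the $a_i$. It thus suffices to show that $X=X(M,W,\Sigma)$ has isolated singularities exactly when these conditions hold.

A symplectic fourfold has isolated singularities if and only if it is terminal, that is, if and only if it has no exceptional crepant divisor. Lemma 3.1 and (3.4) apply to such a divisor: their proofs use only (T3) and the action of $W$, and (T3) holds for $M$ by Lemma 2.3. So if its image lies in some $\mathcal B_a$, then it dominates $\mathcal B_a$. We examine the possible cases.

*Over the generic point of a mirror.* Here the normalization of $X$ in $\mathbb C(M)$ is obtained by blowing up the members of $\Sigma$ and removing the strict transform of $\{\delta=0\}$. It is smooth, and the reflection fixes exactly the exceptional divisor. So $X$ is smooth there.

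*Away from the mirrors.* Here $W$ acts freely, so we may replace $X$ by $M$. Over the generic point of $\mathcal B_{a_i}$, formula (3.6) gives the transversal singularity $xy=t^j$, where $a_i$ is $j$ times a primitive vector. It is smooth if and only if $j=1$. Over the generic point of any other $\mathcal B_a$, the variety $M$ is smooth.

Outside the $\mathcal B_{a_i}$, we have $M=\operatorname{Spec}_{\mathcal B}\bigoplus_\chi\mathcal O(D_\chi)$, which is smooth over the smooth locus of $\mathcal B$. This settles the case $r=2$.

If $r=1$, it remains to consider the curves of singularities $\mathbb C^2/\Gamma$ of $\mathcal B$ over $\phi\ne0$. There $D$ defines a character of $\Gamma$, and $M$ is locally the product of a disc with $(\mathbb C^2\times\mathbb C^\times)/\Gamma$. It has no singularities in codimension two if and only if this character is faithful. This is condition $(\dagger)$. ∎

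**Remark 5.2.** Type (I) with $W=1$ consists of toric hyperkähler varieties, as in [Na4]. By Remark 4.5, $\mathcal Y(d)$ is of type (I) with $m=2$ and $W$ of type $A_1$. Using a subtorus, it is also of type (III), with $S$ of type $A_1$ and $p$ equal to $d$ times the fundamental weight. So the families overlap. We do not determine all coincidences, nor which data give a cone with simply connected smooth locus. ■

## References

[Bea] A. Beauville, *Symplectic singularities*, Invent. Math. 139 (2000).

[BBFJLS] G. Bellamy, C. Bonnafé, B. Fu, D. Juteau, P. Levy, E. Sommers, *A new family of isolated symplectic singularities with trivial local fundamental group*, arXiv:2112.15494.

[BF] R. Bielawski, L. Foscolo, *Hypertoric varieties, W-Hilbert schemes, and Coulomb branches*, arXiv:2304.08125.

[Bi1] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).

[Bi2] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).

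[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[Bon] C. Bonnafé, *On the Calogero-Moser space associated with dihedral groups II. The equal parameter case*, arXiv preprint (2021).

[BLSS] A. Bourget, Q. Lamouret, S. Moura Soysüren, M. Sperling, *Classifying isolated symplectic singularities via 3d N=4 Coulomb branches*, arXiv:2504.05373.

[BFMS] L. Braun, S. Filipazzi, J. Moraga, R. Svaldi, *The Jordan property for local fundamental groups*, Geom. Topol. 26 (2022).

[BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Towards a mathematical definition of Coulomb branches of 3-dimensional N=4 gauge theories, II*, Adv. Theor. Math. Phys. 22 (2018).

[GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).

[Kol] J. Kollár, *Singularities of the minimal model program*, Cambridge University Press, 2013.

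[LL] D. Li, Y. Li, *Isolated symplectic singularities admitting symplectic resolutions*, arXiv:2611.04630.

[Los] I. Losev, *Deformations of symplectic singularities and orbit method for semisimple Lie algebras*, arXiv:1605.00592.

[Na1] Y. Namikawa, *A finiteness theorem on symplectic singularities*, arXiv:1411.5585.

[Na2] Y. Namikawa, *Fundamental groups of symplectic singularities*, arXiv:1301.1008.

[Na3] Y. Namikawa, *Flops and Poisson deformations of symplectic varieties*, Publ. RIMS 44 (2008), with corrections in arXiv:2601.01131; *Poisson deformations of affine symplectic varieties*, Duke Math. J. 156 (2011), and part II, arXiv:0902.2832.

[Na4] Y. Namikawa, *A remark on isolated symplectic singularities with trivial local fundamental group*, arXiv:2309.13877.

[Na5] Y. Namikawa, *Towards a characterization of toric hyperkähler varieties among symplectic singularities*, I and II, arXiv:2408.03012 and arXiv:2603.27454.

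[XZ] C. Xu, Z. Zhuang, *Stable degeneration, non-degenerate forms, and Kaledin's conjecture*, with an appendix by H. Guenancia, arXiv:2606.02401.
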